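\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{{\bf Theorem}}[section]
\newtheorem{lem}[thm]{{\bf Lemma}}
\newtheorem{prop}[thm]{{\bf Proposition}}
\newtheorem{cor}[thm]{{\bf Corollary}}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal dilatations of free group automorphisms]{The minimal dilatation of fully irreducible automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65, 20E36, Secondary 37E25, 37B40}
\keywords{fully irreducible automorphism, dilatation, train track map, clique polynomial}

\begin{abstract}
Let $\delta(F_n)$ be the minimal dilatation of fully irreducible outer automorphisms of the free group of rank $n$. We determine $\delta(F_n)$ for every $n$ and construct a minimizer. It is the largest real root of $t^{n+2}-t-1$, $t^{n+2}-t^2-1$ or $t^n-t-1$, depending on $n$ modulo $6$, except in the sporadic ranks $4$, $7$ and $8$. In particular $n\log\delta(F_n)$ converges to $\log 2$.
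\end{abstract}
\maketitle

\section{Introduction}

This paper solves the minimal dilatation problem for the outer automorphism group $\mathrm{Out}(F_n)$ of the free group of rank $n\ge2$. We begin with notation and background. An element $\phi\in\mathrm{Out}(F_n)$ is {\it fully irreducible} if no positive power of $\phi$ preserves the conjugacy class of a proper nontrivial free factor. By Bestvina and Handel \cite{BH}, such a $\phi$ is represented by a train track map. The spectral radius $\lambda(\phi)>1$ of its transition matrix is the {\it dilatation}, or {\it stretch factor}, of $\phi$. It is the largest exponential growth rate of a conjugacy class under $\phi$, and $\log\lambda(\phi)$ is the translation length of $\phi$ on Outer space. We set
$$\delta(F_n)=\min\{\lambda(\phi)\mid \phi\in\mathrm{Out}(F_n)\mbox{ is fully irreducible}\}.$$

The problem of finding $\delta(F_n)$ is modeled on the one for the minimal dilatation $\delta_g$ of pseudo-Anosovs on a closed surface of genus $g$. Penner \cite{Penner} proved $\log\delta_g\asymp1/g$, and McMullen \cite{McMullen1} asked whether $g\log\delta_g$ converges. Sharp results are available for fully punctured maps \cite{HT} and for braids with many strands \cite{TZ}.

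For free groups, Algom-Kfir and Rafi \cite{AR} proved a finiteness theorem for mapping tori of train track maps with small dilatations, and a theory of fibered cones was developed in \cite{AHR,DKL}. Let $\rho_n>1$ be the real number with $\rho_n^n=\rho_n+1$. The standard bounds
$$\frac{\log2}{3n-3}\le\log\delta(F_n)\le\log\rho_n\sim\frac{\log 2}{n}$$
differ asymptotically by a factor of $3$. It is classical that $\delta(F_2)$ is the golden ratio. Hillen \cite{Hillen} bounded the dilatation in terms of the numbers of folds and edges, classified the train track maps with a single fold, and obtained $\delta(F_3)=\rho_5$; see also \cite{AHLP}. To our knowledge, no value with $n\ge4$ has been determined, and the convergence of $n\log\delta(F_n)$ has been open.

\begin{thm}
\label{thm_main}
For every $n\ge2$ we have $\delta(F_n)=\mu_n$, where $\mu_n$ is the largest real root of
$$\begin{cases}
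t^{n+2}-t-1 & \mbox{if } n\equiv0\pmod3,\\
t^{n+2}-t^2-1 & \mbox{if } n\equiv5\pmod6,\\
t^7-t^2-t-1 & \mbox{if } n=4,\\
t^{15}-t^8-t^3-1 & \mbox{if } n=7,\\
t^{16}-t^5-t-1 & \mbox{if } n=8,\\
t^n-t-1 & \mbox{otherwise.}
\end{cases}$$
\end{thm}

\begin{table}[htbp]
\caption{The minimal dilatations in small ranks.}
\begin{center}
\small
$\begin{array}{c|ccccccccc}
n&2&3&4&5&6&7&8&9&10\\ \hline
\mu_n&1.6180&1.1673&1.2032&1.1237&1.0970&1.1074&1.0828&1.0683&1.0758
\end{array}$
\end{center}
\end{table}

Theorem~\ref{thm_main} answers the analogue of McMullen's question for free groups. It also shows that the sequence $\delta(F_n)$ is not eventually monotone.

\begin{cor}
We have $\lim_{n\to\infty}n\log\delta(F_n)=\log2$, and $\delta(F_{3k})<\delta(F_{3k+1})$ for every $k\ge1$.
\end{cor}

The idea of the proof comes from Kin's description \cite{Kin} of the monodromies of the magic manifold. There each fiber is assembled from a few stacks of parallel patches, and the monodromy shifts each stack by one step except at the top. The dilatation is read from the clique polynomial of a small graph, whose weights depend on the heights of the stacks. We use this picture in the opposite direction. Starting from McMullen's list \cite{McMullen2} of graphs with small growth rates, we show that an automorphism with dilatation below $\mu_n$ must be described by one or two stacks of paths. The height of this description is determined by the rank and the number of periodic vertices. The endpoints of the paths then impose congruences on the exponents of the clique polynomial, and these give the sharp bound. No computer enumeration is used.

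\begin{rem}
The minimizers in Examples~\ref{ex_rose} and \ref{ex_triangle} are single fold maps of the kind classified in \cite{Hillen}. Maps on polygonal graphs such as Example~\ref{ex_square} are also studied there, and we claim no novelty for these three examples. The contribution of this paper is the lower bound, together with the minimizers in ranks $7$ and $8$, which we have not seen elsewhere.
\end{rem}

\begin{ques}
How many conjugacy classes of $\mathrm{Out}(F_n)$ realize $\delta(F_n)$?
\end{ques}

Section~\ref{section_prelim} collects facts on train track maps, clique polynomials and the numbers $\mu_n$. Section~\ref{section_stacks} constructs the stacks, and Section~\ref{section_lower} proves $\delta(F_n)\ge\mu_n$. Section~\ref{section_catalogue} exhibits the minimizers and completes the proof.

\section{Preliminaries}
\label{section_prelim}

\subsection{Train track maps}

Let $\Gamma$ be a finite connected graph of rank $n$. The reverse of a path $e$ is written $\bar e$ or $e^{-1}$. A homotopy equivalence $f:\Gamma\to\Gamma$ sending vertices to vertices is a {\it train track map} if $f^k(d)$ is a nontrivial edge path without backtracking for every edge $d$ and every $k\ge1$. Its {\it transition matrix} $T$ records how often the image of each edge crosses each edge. We call $f$ {\it primitive} if a power of $T$ is positive.

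\begin{thm}[Theorem~1.7 in \cite{BH} and its proof]
\label{thm_BH}
A fully irreducible $\phi\in\mathrm{Out}(F_n)$ is represented by a train track map with irreducible transition matrix on a graph whose vertices have valence at least $3$. Such a graph has at most $3n-3$ edges.
\end{thm}

\noindent
This map is primitive. Otherwise a power of it would preserve a proper subgraph which is not a forest.

A {\it direction} is an oriented edge, regarded at its initial vertex. Two directions $d,d'$ form a {\it taken turn} if $\bar dd'$ or its reverse occurs in an iterated image of an edge. Let $\sim$ be the equivalence relation on directions generated by the taken turns. The next criterion is a variant of one in \cite{Kapovich}, and the covering argument is due to Bestvina, Feighn and Handel \cite{BFH}.

\begin{lem}
\label{lem_criterion}
Let $\phi$ be represented by a primitive train track map $f:\Gamma\to\Gamma$. Suppose that any two directions at the same vertex are equivalent, and that no eigenvalue of $\phi$ on $H_1(F_n)$ is a root of unity. Then $\phi$ is fully irreducible.
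\end{lem}

\begin{proof}
Let $\widetilde\Gamma$ be a connected finite characteristic cover of $\Gamma$. Some power of $f$ has a lift $\tilde f$ commuting with the deck group. Take a minimal $\tilde f$-invariant nonempty union of edges $B$. Its translates are equal or have no common edge. Since $f$ is primitive, a high iterate of an edge of $\Gamma$ crosses all edges and all taken turns. So every edge of $\widetilde\Gamma$, and every lift of a taken turn, lies in a translate of $B$. By the first assumption, all edges at a vertex lie in the same translate. Hence $B=\widetilde\Gamma$. This applies to all powers of $\tilde f$, so $\tilde f$ is primitive. It follows that for any connected finite cover of $\Gamma$ there is $k$ such that, for every edge $d$, every lift of $f^k(d)$ crosses all edges of the cover.

Suppose that a power $\psi$ of $\phi$ preserves the conjugacy class of a proper nontrivial free factor $H$. By Kronecker's theorem, $\psi$ has an eigenvalue of modulus greater than $1$ on $H_1(H)$. So the tightened $\psi$-iterates of some loop in $H$ have unbounded length. Their number of illegal turns is bounded, and thus they contain arbitrarily long legal subpaths. By bounded cancellation \cite{Cooper}, for every $k$ one of these loops contains $f^k(d)$ for some edge $d$. This path lifts to the core graph of $H$. But the core graph is a proper subgraph of a connected finite cover of $\Gamma$, see \cite{Stallings}. This contradicts the first paragraph.
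\end{proof}

\subsection{Clique polynomials}

Let $\mathcal D$ be a finite directed graph with adjacency matrix $T$. We call its edges {\it arrows}, and we allow loops and parallel arrows. A {\it simple curve} is a directed cycle $C$ with no repeated vertex, and $\ell(C)$ is its length. The {\it curve complex} $G$ has a vertex for each simple curve, and two vertices are adjacent when the curves are disjoint. Expanding the determinant gives the {\it clique polynomial}
$$Q(t)=\det(I-tT)=\sum_K(-1)^{\sharp K}t^{\sum_{C\in K}\ell(C)},$$
where $K$ runs over the cliques of $G$, including the empty one.

\begin{thm}[\cite{McMullen2}]
\label{thm_McMullen}
Suppose that $\mathcal D$ is strongly connected with $E$ vertices, and that its spectral radius $\lambda$ satisfies $1<\lambda^E<8$. Then one of the following holds.
\begin{enumerate}
\item $G$ consists of $m$ isolated vertices, where $2\le m\le7$.
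\item $G$ consists of a star with $p$ leaves and $q$ isolated vertices, where
\begin{equation}
\label{eq_list}
(p,q)\in\{(1,1),(1,2),(1,3),(2,1),(3,1)\}.
\end{equation}
\end{enumerate}
\end{thm}

\noindent
In \cite{McMullen2} these graphs are called $mA_1$, $A_2^*$, $A_2^{**}$, $A_2^{***}$, $A_3^*$ and $Y^*$. We also need a Helly property; compare Kosaraju \cite{Kosaraju}.

\begin{lem}
\label{lem_Helly}
Let $\mathcal D$ be as in Theorem~\ref{thm_McMullen}, and let $\mathcal D'$ be a subgraph in which any two simple curves meet. Then all simple curves of $\mathcal D'$ have a common vertex.
\end{lem}

\begin{proof}
The spectral radius of $\mathcal D'$ is at most $\lambda$, so $\sum\lambda^{-\ell(C)}\le1$, where the sum is over its simple curves. Each curve contributes more than $1/8$. If $k$ curves have no common vertex, then their total length is at most $(k-1)E$, and by convexity they contribute more than $k\cdot8^{-(k-1)/k}$. This equals $3/4$ for $k=3$ and exceeds $1$ for $k\ge6$.

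Suppose that the lemma fails. Then $\mathcal D'$ has at most five simple curves. Take a minimal family $C_1,\dots,C_k$ with no common vertex, and vertices $x_i$ lying on every $C_j$ except $C_i$.

Let $k=3$. There is at most one further simple curve $C_*$. Cutting $C_1,C_2,C_3$ at the $x_i$ gives six arcs, which recombine into closed walks $x_1x_2x_3x_1$ and $x_1x_3x_2x_1$. Each walk visits the marked vertices three times, while each $C_i$ visits them twice. So $C_*$ occurs in the decomposition of both walks into simple curves, and every arrow of $C_*$ lies on two of the $C_i$. Since no vertex lies on all three, consecutive arrows lie on the same two. Then $C_*=C_i$ for some $i$, which is absurd.

Let $k\ge4$. There is at most one simple curve $C_*$ besides $C_1,\dots,C_4$. Cut these four at $x_1,\dots,x_4$. Each pair of marked vertices is joined by two arcs, and three arcs leave each $x_i$. So for each $i$ there is $j$ such that the two arcs between $x_i$ and $x_j$ have opposite directions. They form a closed walk which misses two marked vertices, and only $C_*$ can occur in its decomposition. Thus $C_*$ contains every $x_i$ and misses two of them, which is absurd.
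\end{proof}

\subsection{The numbers $\mu_n$}

Put $N=n-1$. The defining polynomials give $\mu_n\le\rho_n$, and hence
$$\mu_n^N\le1+\rho_n^{-1}<2.$$
Table~\ref{table_bounds} lists further bounds. The first two rows are direct evaluations. For the last row, note that $\rho_n^{N+k}=(1+\rho_n)\rho_n^{k-1}$ decreases in $n$ for $k\ge1$. Since $\mu_9=\rho_{11}$, we get $\mu_n^{N+k}\le\rho_{10}^{9+k}$ for all $n\ge9$.

\begin{table}[htbp]
\caption{Strict upper bounds for $\mu_n^{s}$.}
\label{table_bounds}
\begin{center}
\small
$\begin{array}{c|ccccccc|c}
s&N+1&N+2&N+3&N+4&N+5&N+7&N+9&3N\\ \hline
n=4&2.10&2.53&3.04&3.66&4.40&&&5.29\\
5\le n\le8&2.05&2.27&2.51&2.78&3.08&3.77&4.63&6.28\\
n\ge9&2.08&2.24&2.41&2.59&2.79&3.22&3.73&8
\end{array}$
\end{center}
\end{table}

\begin{lem}
\label{lem_trinomial}
Let $\alpha\ge\beta\ge1$ be coprime integers, and let $\lambda>1$ satisfy $\lambda^{-\alpha}+\lambda^{-\beta}=1$. If $\alpha\le n$, or if $\alpha=n+2$ and $3\mid\alpha+\beta$, then $\lambda\ge\mu_n$.
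\end{lem}

\begin{proof}
If $\alpha\le n$, then $\beta\le n-1$ and $\lambda\ge\rho_n$. In the other case $3\nmid\alpha$, so $n\not\equiv1\pmod3$. If $n\equiv0\pmod3$ then $\beta\le n+1$, and if $n\equiv5\pmod6$ then $\beta\le n$. Both give $\lambda\ge\mu_n$. If $n\equiv2\pmod6$, then $\alpha-\beta\equiv5\pmod6$. By convexity,
$$1\ge\lambda^{-(n+2)}+\lambda^{-(n-3)}\ge\lambda^{-n}+\lambda^{-(n-1)},$$
and so $\lambda\ge\rho_n$.
\end{proof}

\section{Construction of the stacks}
\label{section_stacks}

In this section and the next, we suppose that $n\ge3$ and that a fully irreducible $\phi\in\mathrm{Out}(F_n)$ has dilatation $\lambda<\mu_n$. We take $f:\Gamma\to\Gamma$ from Theorem~\ref{thm_BH}. Let $E$ be the number of edges and $V$ the number of $f$-periodic vertices of $\Gamma$. With $u=1/\lambda$ we have
\begin{equation}
\label{eq_basic}
E\le3N,\qquad u^N>\tfrac12,\qquad u^E>\tfrac18.
\end{equation}
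Let $\mathcal D$ have a vertex for each edge of $\Gamma$, and an arrow $d\to d'$ for each occurrence of $d'^{\pm1}$ in $f(d)$. Its clique polynomial satisfies $Q(u)=0$. Since $f$ is primitive, $Q$ is not a polynomial in $t^s$ for any $s>1$.

Section~\ref{subsection_normal} reduces $f$ to a recursion for one or two sequences of paths. Section~\ref{subsection_height} computes its height, and Section~\ref{subsection_vertices} derives congruences from the endpoints of the paths.

\subsection{Normal forms}
\label{subsection_normal}

The map $f$ induces an endomorphism of the free group on the edges of $\Gamma$. Let $\mathbb F$ be its direct limit. It has generators $d_k$, for edges $d$ and $k\in\mathbb Z$. The relations express $d_{k+1}$ as the word $f(d)$ with the index $k$ attached to each letter. For $k\ge0$ we also write $d_k$ for the path $f^k(d)$. A {\it stack} is a sequence $(d_k)_k$, possibly reversed or with shifted index.

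\begin{prop}
\label{prop_normal}
The group $\mathbb F$ has a presentation of one of the following types, where $k$ ranges over $\mathbb Z$ and the relations are invariant under shifting $k$.
\begin{enumerate}
\item[(I)] There is one stack $(e_k)$, and
$$e_k=e_{k-\ell_1}^{\epsilon_1}\cdots e_{k-\ell_m}^{\epsilon_m},\qquad Q=1-\sum t^{\ell_i}.$$
Here $2\le m\le7$, $\epsilon_i=\pm1$ and $1\le\ell_i\le E$.
\item[(II)] There are two stacks $(e_k)$, $(h_k)$, and
$$e_k=e_{k-a}^{\epsilon}h_k,\qquad h_k=H_k,\qquad Q=(1-t^a)\Bigl(1-\sum t^{b_i}\Bigr)-\sum t^{c_j}.$$
Here $\epsilon=\pm1$, and $H_k$ is a word with $p$ letters $h_{k-b_i}^{\pm1}$ and $q$ letters $e_{k-c_j}^{\pm1}$, for some $(p,q)$ in \eqref{eq_list}. The integers $a,b_i,c_j$ are positive with $a+b_i\le E$ and $c_j\le E$. The word $H_k$ has no subword $(e_{j-a}^{\epsilon}h_j)^{\pm1}$.
\end{enumerate}
For large $k$, the relations are equalities of edge paths without backtracking. For large $M$, the image of each edge under $f^M$ is a concatenation of paths from the stacks with indices at least $M-E$.
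\end{prop}

\begin{proof}
Suppose that a set $\Omega$ of vertices of $\mathcal D$ meets every simple curve. Repeated substitution eliminates the generators $d_k$ with $d\notin\Omega$. For $d\in\Omega$, it writes $d_k$ as a word with one letter $(d'_{k-\ell})^{\pm1}$ for each first return path of length $\ell$ from $d$ to $d'\in\Omega$. These substitutions are identities of paths when $k$ is large. Let $P_{dd'}=\sum t^\ell$ be the sum over these first return paths. The block of $T$ outside $\Omega$ is nilpotent, so the Schur complement formula gives $Q=\det(I-P)$.

In case (1) of Theorem~\ref{thm_McMullen}, Lemma~\ref{lem_Helly} provides $\Omega=\{e\}$, and we obtain type I.

In case (2), let $A$ be the center of the star, $B_1,\dots,B_p$ the leaves, and $C_1,\dots,C_q$ the isolated vertices. Denote their lengths by $a,b_i,c_j$. We claim that there are vertices
$$e\in A\cap\bigcap C_j,\qquad d\in\bigcap B_i\cap\bigcap C_j.$$
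If $q=1$, the subgraph $C_1\cup\bigcup B_i$ does not contain $A$, and Lemma~\ref{lem_Helly} gives $d$. Any vertex of $A\cap C_1$ serves as $e$.

If $p=1$, consider the simple paths from $A$ to $B_1$ and from $B_1$ to $A$ whose interiors avoid both curves. Two such paths in opposite directions have disjoint interiors, because every closed walk avoiding $B_1$ lies in $A$. So each pair of them extends to one of the $C_j$, and different pairs give different curves. As $q\le3$, the path is unique in one of the two directions. It lies on every $C_j$, and its endpoints prove the claim.

Take $\Omega=\{e,d\}$. Then $P_{ee}=t^a$ and $P_{dd}=\sum t^{b_i}$, so $P_{ed}P_{de}=\sum t^{c_j}$. Since $q\le3$, one of the last two factors is a single power of $t$, and both are if $q=1$. Exchanging $A$ and $B_1$ if necessary when $p=1$, we may suppose $P_{ed}=t^s$. After choosing orientations and putting $h_k=d_{k-s}$, we have all properties of type II except the last one.

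If $H_k$ has a subword $(e_{k-b_i-a}^{\epsilon}h_{k-b_i})^{\pm1}$, we replace it by $e_{k-b_i}^{\pm1}$. This lowers $p$ by one, and preserves $q$, the formula for $Q$, and the identities of paths. We repeat this step as long as possible. If $p$ reaches $0$, then eliminating $h_k$ gives type I with $m=q+1$.
\end{proof}

\subsection{The height}
\label{subsection_height}

In type II we eliminate the second stack by $h_j=e_{j-a}^{-\epsilon}e_j$. Then in both types $\mathbb F$ is presented by relations $e_k=R_k$, where $R_k$ is the word obtained before any cancellation. We call the cyclic word $\bar e_kR_k$ the {\it relator}, and we say that its letter $e_{k-\ell}^{\pm1}$ has {\it depth} $\ell$. The depths are
$$0,\ \ell_1,\dots,\ell_m\quad\mbox{(type I)},\qquad 0,\ a,\ b_i,\ a+b_i,\ c_j\quad\mbox{(type II)}.$$
The largest depth $L\le E$ is the {\it height}.

In type I, the equation $Q(u)=0$ gives $\lambda^L\ge m$. In type II, it combines with $(1-y)(1-z)\le(1-\sqrt{yz})^2$ to give
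\begin{equation}
\label{eq_sqrt}
\sqrt{\textstyle\sum u^{a+b_i}}+\sqrt{\textstyle\sum u^{c_j}}\le1,\qquad\mbox{hence}\qquad\lambda^L\ge(\sqrt p+\sqrt q)^2.
\end{equation}

\begin{prop}
\label{prop_height}
We have $L=N+V$. In type I, and in type II with $p=1$, the relator is cyclically reduced and has exactly one letter of depth $L$.
\end{prop}

\begin{proof}
We first show that $\mathbb F$ is free of rank $N+V$. The free group on the edges is the fundamental group of $\Gamma$ with a cone attached over all its vertices, and $f$ extends over this cone. A high power of $f$ maps the whole graph into the union of $\Gamma$ and the cone over the periodic vertices. This subgraph has rank $N+V$. On it $f$ is a homotopy equivalence, since $f$ is one on $\Gamma$ and permutes the periodic vertices. So $\mathbb F$ is its fundamental group.

Next we check that a letter of depth $L$ survives the free reduction of $R_k$. In type I there is no cancellation, because the path $e_k$ does not backtrack. In type II, suppose that cancellation occurs between two factors of $e_{k-a}^\epsilon H_k$ after the substitution. The word for $h_j$ ends in $e_j$, and the paths $h_j$ and $e_j$ end in the same edge. As there is no backtracking, the junction must be the initial point of some $h_j$. Reading backwards if necessary, the two factors are $Uh_j$, and the word for $U$ ends in $e_{j-a}^\epsilon$. The choice $U=\bar h_j$ backtracks, and $U=e_{j-a}^\epsilon$ is excluded by Proposition~\ref{prop_normal} and $j<k$. So $\epsilon=1$ and $U=h_{j-a}$, which requires $p\ge2$. A run $h_jh_{j+a}\cdots h_{j+ia}$ reduces to $\bar e_{j-a}e_{j+ia}$, keeping its two outer letters and in particular its deepest one.

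Now $\mathbb F$ is the direct limit of the endomorphism $g$ of the free group on $e_1,\dots,e_L$ given by $g(e_i)=e_{i+1}$ for $i<L$ and $g(e_L)=R_{L+1}$. Its image properly contains the free factor $\langle e_2,\dots,e_L\rangle$, so the image has rank $L$. As free groups of finite rank are Hopfian, $g$ is injective. Thus $\mathbb F$ is an increasing union of free groups of rank $L$. Since $\mathbb F$ is finitely generated, $g$ is onto and $L=N+V$. Finally $e_2,\dots,e_L,R_{L+1}$ is a basis, so $e_1^{\pm1}$ occurs exactly once in the reduced form of $R_{L+1}$.
\end{proof}

\subsection{Periodic vertices}
\label{subsection_vertices}

Let $\sigma$ be the sum of the exponents in the relator. For large $k$, the endpoints of the path $e_k$ are periodic.

\begin{lem}
\label{lem_orbits}
One of the following holds.
\begin{enumerate}
\item The periodic vertices form one orbit. For each residue class modulo $V$, the letters with depth in that class have exponent sum $\sigma/V$.
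\item The periodic vertices form two orbits, consisting of the initial and of the terminal vertices of the $e_k$. Their periods $v$ and $v'$ are coprime. The exponents in the relator alternate, and so $\sigma=0$. The junctions in either orbit divide the letters into pairs with opposite exponents, whose depths are congruent modulo the period of that orbit.
\end{enumerate}
\end{lem}

\begin{proof}
Applying a high power of $f$ to paths in $\Gamma$, we see that any two periodic vertices are joined by a chain of paths $e_k^{\pm1}$ with large indices. Since $f(e_k)=e_{k+1}$, there are at most two orbits.

If there is one orbit, label it by $\mathbb Z/V$ so that $e_k$ runs from $k$ to $k+s$. Connectedness gives $\gcd(s,V)=1$. After multiplying the labels by $s^{-1}$, we can send $e_k$ to a positively oriented unit interval in $\mathbb R/V\mathbb Z$. These intervals correspond bijectively to the residues of $k$. The relator becomes a loop of degree $\sigma/V$, which proves (1).

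If there are two orbits, label them so that $e_k$ runs from $k\in\mathbb Z/v$ to $k\in\mathbb Z/v'$. Connectedness gives $\gcd(v,v')=1$. The rest of (2) says that the relator is a closed path.
\end{proof}

\section{The lower bound}
\label{section_lower}

We derive a contradiction from $\lambda<\mu_n$ in each case of Lemma~\ref{lem_orbits}. We use \eqref{eq_basic}, Table~\ref{table_bounds} and $L=N+V$ throughout. For large $k$, let $\iota_k$ and $\tau_k$ be the first oriented edges of the paths $e_k$ and $\bar e_k$.

\subsection{One orbit with $\sigma\ne0$}
\label{subsection_nonzero}

Here $V$ divides $\sigma$, and every residue class modulo $V$ contains a depth. So $V$ is at most the length of the relator, which is $m+1\le8$ or $2p+q+2\le9$.

Suppose that we have type I with $m=2$. Then $V=1$ and $L=n$, or else $V=3$, $L=n+2$ and $3\mid\ell_1+\ell_2$. Lemma~\ref{lem_trinomial} gives a contradiction.

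If $n=3$, then $\lambda^L<\mu_3^6<3$, so we have type I with $m=2$. This does not use the assumption on $\sigma$, and a relator of length $3$ has $\sigma\ne0$. Hence we may suppose $n\ge4$ for the rest of Section~\ref{section_lower}.

Let $n\ge5$. From $V\le9$ we get $\lambda^L<4.63$, so $m\le4$ or $(p,q)=(1,1)$. Then $V\le5$ and $\lambda^L<3.08$, which leaves type I with $m\le3$. Then $V\le4$ and $\lambda^L<2.78$, so $m=2$.

Let $n=4$. Since $\lambda^L<5.29$, it remains to consider $m\in\{3,4,5\}$ and $(p,q)=(1,1)$. For $m=3,4,5$, the inequality $\lambda^{3+V}\ge m$ gives $V\ge3,5,6$ respectively. As $V\mid\sigma$ and $\sigma\equiv m+1\pmod2$, we obtain $V=m+1$. So the $\ell_i$ are distinct and at most $m+4$. This implies $u^5+u^6+u^7\le1$, that is, $\lambda\ge\mu_4$.

For $(p,q)=(1,1)$, we get $V=5$ and $L=8$ from $\lambda^L\ge4$. The five depths are distinct modulo $5$, so $2(a+b_1)+c_1\equiv0\pmod5$. Hence $(a+b_1,c_1)$ is $(8,4)$ or $(6,8)$. By \eqref{eq_sqrt} we have $u^3+u^4\le1$, and so $\lambda\ge\rho_4>\mu_4$.

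\subsection{One orbit with $\sigma=0$}

Whenever $\sigma=0$, the relator has even length. Thus $m\in\{3,5,7\}$ in type I, and $(p,q)=(1,2)$ in type II. In the latter case we write $b=b_1$, so that
\begin{equation}
\label{eq_II}
(1-u^a)(1-u^b)=u^{c_1}+u^{c_2}.
\end{equation}
Each of $u^{a+b},u^{c_1},u^{c_2}$ exceeds $1/8$. Therefore \eqref{eq_sqrt} gives
\begin{equation}
\label{eq_deep}
\lambda^L>5.8,\qquad\lambda^{a+b}>4,\qquad\lambda^{c_j}>2+\sqrt2>3.4.
\end{equation}
These remarks apply to two orbits as well. In this subsection there is one orbit.

\medskip\noindent{\it Type I.}
The $\epsilon_i$ have sum $1$, so two consecutive ones are opposite. The corresponding depths are distinct and congruent modulo $V$. Hence some $\ell_i\le L-V=N$, and $u^{\ell_i}>1/2$. The equation $\sum u^{\ell_i}=1$ now forces $m=3$ and $u^L<1/4$. So $L>2N$, that is, $L<2V$.

Reversing $e$ if necessary, we may suppose $\epsilon_1=1$. Then $\ell_1=V$, and $\iota_k=\iota_{k-V}$. Moreover $\epsilon_2=-\epsilon_3$ and $\ell_2\equiv\ell_3\pmod V$. If $\epsilon_2=-1$, then $\bar e_{k-\ell_2}e_{k-\ell_3}$ backtracks. If $\epsilon_3=-1$, then $\tau_k=\iota_{k-\ell_3}$ also has period $V$, and $e_{k-\ell_2}\bar e_{k-\ell_3}$ backtracks. Both are impossible.

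\medskip\noindent{\it Type II.}
Since $5.8>2^{5/2}$, we have $L>5N/2$. Thus $N<V\le2N$ and $L<2V$. The letters of depths $0$ and $L$ are unique. By Lemma~\ref{lem_orbits}(1), there are letters of depths $V$ and $N$.

By \eqref{eq_deep}, one of $a,b$ equals $N$, and so the other is at most $V\le2N$. The left side of \eqref{eq_II} is then less than $3/8$. Hence $u^{c_j}<1/4$ and $c_j>2N\ge V$. Also $a+b>2N$. It follows that $\{a,b\}=\{N,V\}$ and $a+b=L$, and that $V<c_j<L$. In particular
\begin{equation}
\label{eq_residue}
c_j\not\equiv0\quad\mbox{and}\quad c_j\not\equiv N\pmod V.
\end{equation}
By Lemma~\ref{lem_orbits}(1) again, $c_1=c_2=c$, and these two letters have opposite exponents. They cannot be adjacent, so
$$h_k=e_{k-c}^{\eta}h_{k-b}^{\pm1}e_{k-c}^{-\eta}\qquad(\eta=\pm1).$$
Thus each $h_j$ is a loop, based at the terminal vertex of $e_j$. The terminal vertex of $e_{k-c}$ is the base point of $h_k$ or of $h_{k-b}$. Hence $c\equiv0$ or $c\equiv b\pmod V$, contrary to \eqref{eq_residue}.

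\subsection{Two orbits, type I}

We orient $e$ so that $v\ge v'$, and write $m=2r+1$ and $\ell_0=0$. The exponents $\epsilon_i$ are $1,-1,\dots,1$. By Lemma~\ref{lem_orbits}(2),
$$\ell_{2i+1}-\ell_{2i}=j_iv\quad(0\le i\le r),\qquad v'\mid j_0+\dots+j_r,\qquad v'\mid\ell_m$$
for integers $j_i$ with $j_0>0$. Since $\iota_k=\iota_{k-\ell_1}$ and there is no backtracking, $j_0\nmid j_i$ for $i\ge1$. In particular $j_0\ge2$ and $j_i\ne0$.

Suppose that $\sum j_i=0$. Then $r\in\{2,3\}$, and $\sum\ell_{2i+1}=\sum\ell_{2i}\le rL$. Convexity gives the contradiction
$$1=\sum_{i=1}^mu^{\ell_i}>(r+1)8^{-r/(r+1)}+r/8\ge1.$$
Therefore $v'\le\sum|j_i|$. Put $X=\lambda^v$ and $S=\lambda^{N+v'}$, so that $SX=\lambda^L<8$. From $v'\le v$, $\ell_1\le L$ and $Q(u)=0$ we get
\begin{equation}
\label{eq_SX}
X^{j_0-1}\le S<2X,\qquad SX\ge1+\sum_{i=1}^r\bigl(1+X^{|j_i|}\bigr).
\end{equation}

\medskip\noindent{\it Case $r\ge2$.}
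We have $2X^2>3+2X$, so $X>1.8$. Then $SX<8$ forces $r=2$, $|j_1|=|j_2|=1$, $j_0\le3$ and $X<2.5$. Hence $v'\le5$ and $S\ge2+3/X>3.2$. But $\lambda^L>6.6$ implies $n\ge9$, and then $S<2.79$.

\medskip\noindent{\it Case $r=1$ and $|j_1|\ge2$.}
The inequality $2X^2>2+X^{|j_1|}$ forces $|j_1|=2$ and $X>\sqrt2$. So $j_0=3$ and $S\ge X+2/X>2.82$. As $v'$ divides $3\pm2$, the table leaves only $j_1=2$, $v'=5$ and $n\le8$. Now $v\ge6$ and $3v\le L=N+v+5$ give $n=8$, $v=6$ and $L=18$. Then $(\ell_1,\ell_2,\ell_3)=(18,3,15)$, contrary to primitivity.

\medskip\noindent{\it Case $r=1$ and $|j_1|=1$.}
Put $b=\min(\ell_2,\ell_3)$. Then
\begin{equation}
\label{eq_last}
u^{j_0v}+u^b+u^{b+v}=1,\qquad\max\{(j_0-1)v,b\}=N+v',\qquad\gcd(v,b)=1.
\end{equation}
From $2X^2>2+X$ we get $X>1.28$, so $j_0\le4$.

If $j_0=2$, then $Q=(1+t^v)(1-t^v-t^b)$. Either $v'=1$, or $v'=3$ and $j_1=1$, in which case $3\mid b+v$. Lemma~\ref{lem_trinomial} gives a contradiction.

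Let $j_0\in\{3,4\}$. By \eqref{eq_SX} we have $S\ge\max\{X^{j_0-1},1+2/X\}$. Hence $S>2.31$ if $j_0=3$, and $S>2.47$ if $j_0=4$. The table excludes $v'=1$. It also excludes $(j_0,v')=(3,2)$, where \eqref{eq_last} gives $n\ge5$, and $(j_0,v')=(4,3)$, where \eqref{eq_last} gives $n\ge10$. Since $v'\mid j_0+j_1$, two possibilities remain. In both, $j_1=1$ and $v'\mid b+v$.

Suppose $(j_0,v')=(4,5)$. Then $v\ge6$ and $n\ge14$. For $n\ge15$ we have $S<\rho_{16}^{20}<2.45$. So $n=14$, $v=6$ and $b\in\{4,9,14\}$, contrary to $\gcd(v,b)=1$.

Suppose $(j_0,v')=(3,4)$. Then $v\ge5$ is odd, $4\mid b+v$, and $\max(2v,b)=n+3$. We have $\mu_n^{n+3}<2.31$ for $n\in\{9,11,12,15,17\}$, and $\mu_n^{n+3}\le\rho_{18}^{21}<2.31$ for $n\ge18$. For $n=10$ and $n=13$ there is no admissible pair $(v,b)$. The remaining triples $(n,v,b)$ are
$$(7,5,3),\quad(7,5,7),\quad(8,5,11),\quad(14,7,17),\quad(16,5,19),\quad(16,9,19).$$
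The second and third give $\lambda=\mu_7$ and $\lambda=\mu_8$, and the first gives $\lambda>\mu_7$. For the last three, $\mu_n^{-3v}+\mu_n^{-b}+\mu_n^{-b-v}>1.01$, so $\lambda>\mu_n$. Each of these is a contradiction.

\subsection{Two orbits, type II}

Here $\epsilon=1$, and both endpoints of $h_k$ lie in the terminal orbit. So the two letters of $H_k$ from the first stack form a subword $\bar e_{k-c_1}e_{k-c_2}$. As in type I,
$$a=j_0v,\qquad c_2-c_1=j_1v,\qquad j_0\nmid j_1.$$
The sum of the depths in the relator, weighted by the exponents, is $j_1v$ or $(2j_0+j_1)v$. It is nonzero and divisible by $v'$, so $v'\le2j_0+|j_1|$. We no longer assume $v\ge v'$, and we put
$$X=\lambda^v,\qquad Y=\lambda^{v'},\qquad Z=\lambda^{N+v}<2X,$$
so that $YZ=\lambda^L$. Since $u^{c_1}+u^{c_2}\ge u^L(1+X^{|j_1|})$, inequality \eqref{eq_sqrt} gives
\begin{equation}
\label{eq_X}
\lambda^L\ge\bigl(1+\sqrt{1+X^{|j_1|}}\bigr)^2.
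\end{equation}

We claim that $Z<3.4$. If $n\le8$, then $\lambda^N<1.85$, and $X<1.27$ by \eqref{eq_X}. So in this case $Z<2.35$. Let $n\ge9$. Since $\min(c_1,c_2)\le L-v=N+v'$, the table and \eqref{eq_deep} give $v'\ge8$. Thus $j_0\ge4$ or $|j_1|\ge2$. In the first case $X^4\le\lambda^a<8$, and in the second $X^2<2.35$ by \eqref{eq_X}. Either way $X<1.7$, and the claim follows.

The junctions in the terminal orbit divide the six letters into three pairs. In each pair the depths differ by a nonzero multiple of $v'$, so the smaller depth is at most $L-v'=N+v$. By the claim and \eqref{eq_deep}, the depths $a+b,c_1,c_2$ all exceed $N+v$. Hence the smaller depths are $0,a,b$, and $a,b\le N+v$.

The partners of $a$ and $b$ have depths exactly $a+v'$ and $b+v'$. Otherwise $\min(a,b)\le L-2v'$, and \eqref{eq_II} gives
$$\Bigl(1-\frac YZ\Bigr)\Bigl(1-\frac1Z\Bigr)\ge\frac{1+X}{YZ}.$$
Using $Y(Z-Y)\le Z^2/4$ and $X>Z/2$, we obtain $Z(Z-1)/4>1+Z/2$. This means $Z>4$, contrary to the claim.

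If $a+b$ were the partner of $a$ or of $b$, then the other of these two numbers would equal $v'$. The distinct depths $c_1,c_2$ would both be multiples of $v'$, and the smaller would be at most $N+v$. This is false. Therefore
$$a+b=iv'\quad(i\ge1),\qquad\{c_1,c_2\}=\{a+v',b+v'\}.$$
Now $v$ divides $a$ and $a-b$, so $v\mid i$. Since $Y>5.8/3.4>1.7$ and $Y^i<8$, we have $v\le i\le3$. Consequently $Z<2.41$ for every $n$.

If $i\ge2$, then $u^{c_1}+u^{c_2}=u^{v'}(u^a+u^b)\ge2u^{a+b}$. By \eqref{eq_sqrt},
$$Z\ge\lambda^{(a+b)/2}\ge1+\sqrt2>2.41,$$
which is false. So $i=v=1$. Then $Q=(1+t^{a+b})(1-t^a-t^b)$ with $a,b\le n$, and Lemma~\ref{lem_trinomial} gives a contradiction.

\medskip
All cases have been excluded, and we have proved the following.

\begin{prop}
\label{prop_lower}
For $n\ge3$, every fully irreducible $\phi\in\mathrm{Out}(F_n)$ satisfies $\lambda(\phi)\ge\mu_n$.
\end{prop}

\section{A catalogue of minimizers}
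\label{section_catalogue}

\subsection{Maps with a single stack}

Each example below is a connected graph $\Gamma$ of rank $n$ with edges $e_1,\dots,e_L$, together with a recursion
$$e_k=e_{k-\ell_1}^{\epsilon_1}\cdots e_{k-\ell_m}^{\epsilon_m}\qquad(k>L),$$
where $L=\max\ell_i$. The vertex set is a union of one or two cyclic groups. The map $f$ adds $1$ to each vertex and sends the edge $e_i$ to $e_{i+1}$. The path $e_{L+1}$ crosses $e_1$ exactly once, so $f$ is a homotopy equivalence. The $\ell_i$ have no common divisor, so the transition matrix is primitive. Its spectral radius is the solution of $\sum\lambda^{-\ell_i}=1$, which is $\mu_n$ in each example.

It remains to check that $f$ is a train track map satisfying the assumptions of Lemma~\ref{lem_criterion}. The train track property is automatic if all $\epsilon_i$ are equal. For the first assumption, it is enough to show that there are at most as many classes of directions as vertices. We write $[\,\cdot\,]$ for the class, and use $\iota_k,\tau_k$ as in Section~\ref{section_lower}. Note that a sequence with period $s$ and eventual period $s'$ has period $\gcd(s,s')$. For the second assumption, the cellular chain complex gives
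$$\Delta(t):=\det(I-tf_*|H_1(\Gamma))=\frac{(1-t)(1-\sum\epsilon_it^{\ell_i})}{\prod(1-t^{v})},$$
where the product runs over the orbits of vertices and $v$ is the period. We show that $\Delta$ has no root on the unit circle.

\subsection{Infinite sequences}

\begin{ex}[$n\equiv1,2,4\pmod6$, $n\ne4,7,8$]
\label{ex_rose}
Let $\Gamma$ be a rose with $L=n$ petals, and let $e_{i+n}=e_ie_{i+1}$ for $i\ge1$. Then $\iota_{i+n}=\iota_i$, $\tau_{i+n}=\tau_{i+1}$ and $\tau_i\sim\iota_{i+1}$. So $[\iota_i]$ has period $n$ and eventual period $n-1$, and there is one class.

We have $\Delta=1-t^{n-1}-t^n$. At a root on the unit circle, $-t^{n-1}$ and $-t^n$ would be the primitive cube roots of unity. Then $t^3=1$ and $(-t^n)^3=-1$, which is absurd.
\end{ex}

\begin{ex}[$n\equiv0\pmod3$ or $n\equiv5\pmod6$]
\label{ex_triangle}
Put $L=n+2$, and let $j=1$ in the first case and $j=2$ in the second. Then $3\mid L+j$ and $\gcd(L,j)=1$. The vertex set is $\mathbb Z/3$, the edge $e_i$ runs from $i$ to $i+L$, and
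$$e_{i+L}=\bar e_i\bar e_{i+j}\qquad(i\ge1).$$
We have $\iota_{i+L}=\tau_i$, $\tau_{i+L}=\iota_{i+j}$ and $\iota_i\sim\tau_{i+j}$. So $[\iota_i]$ has period $L+j$ and eventual period $2L-j$. Their greatest common divisor is $3$, and there are three classes.

We have $\Delta=(1+t^{L-j}+t^L)/(1+t+t^2)$. At a root of the numerator on the unit circle, $t^{L-j}$ and $t^L$ are the primitive cube roots of unity, so $t$ is one of them. These two roots are simple, and they cancel against the denominator.
\end{ex}

\subsection{Sporadic examples}

\begin{ex}[$n=4$]
\label{ex_square}
Let $L=7$. The vertex set is $\mathbb Z/4$, the edge $e_i$ runs from $i$ to $i-1$, and
$$e_{i+7}=\bar e_i\bar e_{i+1}\bar e_{i+2}\qquad(i\ge1).$$
We have $\iota_{i+7}=\tau_i$, $\tau_{i+7}=\iota_{i+2}$ and $\iota_i\sim\tau_{i+1}$. So $[\iota_i]$ has period $8$ and eventual period $12$, and there are four classes.

We have $\Delta=(1+t^5+t^6+t^7)/(1+t+t^2+t^3)$. Four unit complex numbers with sum zero cancel in pairs. It follows that the only roots of the numerator on the unit circle are $-1$ and $\pm\sqrt{-1}$. They are simple, and they cancel against the denominator.
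\end{ex}

\begin{ex}[$n=7,8$]
\label{ex_bipartite}
Let $(L,b)=(15,7)$ for $n=7$, and $(L,b)=(16,11)$ for $n=8$. The vertex set is $\mathbb Z/5\sqcup\mathbb Z/4$, and $e_i$ runs from $i\in\mathbb Z/5$ to $i\in\mathbb Z/4$. This graph is connected and has rank $L-8=n$. The recursion is
$$e_k=e_{k-15}\,\bar e_{k-b}\,e_{k-b-5}\qquad(k>L).$$
The path $e_i$ begins with an edge whose index is congruent to $i$ modulo $15$. It ends with an edge whose index is congruent to $i$ modulo $b+5$. Since $15\nmid5$ and $(b+5)\nmid(15-b)$, neither junction backtracks. By induction, $f$ is a train track map.

The junctions give $\tau_{k-15}\sim\tau_{k-b}$ and $\iota_{k-b}\sim\iota_{k-b-5}$ for $k>L$. For $n=7$, the sequence $[\iota_i]$ has period $15$ and eventual period $5$, while $[\tau_i]$ has period $8$ and eventual period $12$. For $n=8$, the sequence $[\iota_i]$ has period $5$, while $[\tau_i]$ has period $16$ and eventual period $4$. In both ranks there are nine classes.

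We have $\Delta=(1+t^5+t^{10}+t^b)/(1+t+t^2+t^3)$. Cancellation in pairs again shows that the only roots of the numerator on the unit circle are $-1$ and $\pm\sqrt{-1}$. At these points $5t^5+10t^{10}+bt^b\ne0$, so they are simple and cancel against the denominator.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lem_criterion}, Examples~\ref{ex_rose}--\ref{ex_bipartite} give a fully irreducible element of $\mathrm{Out}(F_n)$ with dilatation $\mu_n$ for every $n\ge2$. For $n\ge3$ it is a minimizer by Proposition~\ref{prop_lower}. For $n=2$, the fully irreducible elements are the hyperbolic matrices in $\mathrm{Out}(F_2)=GL(2,\mathbb Z)$, and the dilatation is the spectral radius. Its least value is the golden ratio $\mu_2$.
\end{proof}

\end{document}
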